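\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\bu}{\mathbf u}
\newcommand{\bc}{\mathbf c}
\newcommand{\br}{\mathbf r}
\newcommand{\bt}{\mathbf t}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{\bfseries Finiteness and strong weight bounds\\ for eigenforms modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

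\begin{document}
\maketitle

\begin{abstract}
We consider the reductions modulo \(p^m\) of the normalized cuspidal eigenforms of a fixed level \(N\) prime to \(p\) and of arbitrary weight. We prove that there are finitely many, for every prime \(p\) and every \(m\), as conjectured by Kiming, Rustom and Wiese. Every prime-to-\(p\) eigensystem modulo \(p^m\) occurs in weight at most \(p^{mC^{\log^*m}}\). For \(p=5\) and \(N=1\), some require weight at least \(5^{2m-11}/m^2\), which answers a question of Rustom in the negative. The proofs treat Hecke operators as band matrices acting on Laurent series on the supersingular annuli.
\end{abstract}

\tableofcontents

\part{General theory}

\section{Introduction and main results}

\subsection{The problem}

Let \(p\) be a prime and let \(N\geq1\) be prime to \(p\). This paper concerns the reductions modulo \(p^m\) of the normalized cuspidal eigenforms on \(\Gamma_1(N)\), all weights being allowed. These reductions are called \emph{strong} eigenforms modulo \(p^m\). Since the coefficient field varies with the form, it is not evident that their number is finite. Kiming, Rustom and Wiese conjectured that it is \cite[Conjecture~1]{KRW}.

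\begin{conjecture}\label{conj}
For all \(N\), \(p\nmid N\) and \(m\geq1\), the set of strong eigenforms modulo \(p^m\) on \(\Gamma_1(N)\) is finite.
\end{conjecture}

The case \(m=1\) is a theorem of Jochnowitz \cite{Jo}. In \cite{KRW} the conjecture is proved for forms of bounded slope. It is also shown there, by an argument of Calegari, that for \(p\geq5\) every strong eigenform modulo \(p^m\) is a modular form modulo \(p^m\) of bounded weight. This does not settle the conjecture, because a single weight can contain infinitely many eigenforms modulo \(p^2\) \cite{CE}. In level one, evidence came from the congruences of Hatada \cite{Ha} and of Calegari and Emerton \cite{CE}, from the computations of Coleman and Stein \cite{CS}, and from Rustom's determination of the eigensystems modulo \(2^7\) \cite{R19}. Bergstr\"om and de Vries \cite{BdV} proved that the traces of Hecke operators are periodic in the weight modulo every prime power.

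The work closest to ours is Rustom's recent paper \cite{R26}. Using transfer maps between modular-symbol modules and computer verification, he classifies the prime-to-\(p\) eigensystems of level one modulo \(2^8\), \(3^4\), \(5^3\) and \(7^2\). There are \(48\), \(159\), \(1100\) and \(315\) of them, and they occur in weights at most \(90\), \(214\), \(598\) and \(380\). Each modulus requires its own Hecke operator identities. He ends by asking whether, for every \(p\), weights of size \(O(p^m)\) suffice modulo \(p^m\).

We prove Conjecture~\ref{conj}, give a weight bound for every prime power and every level prime to \(p\), and answer this question. We restrict modular forms to a circle in each supersingular disc. There a Hecke operator becomes an infinite matrix whose entries decay away from the diagonal and vary \(p\)-adically analytically along it. The first step is to show, using \(U_p\), that spectral radii do not depend on the circle. It follows that resolvents decay at a uniform rate, and hence that the spectrum is compact. The second step bounds the resolvents, using a differential equation of bounded order satisfied by approximate eigenvectors.

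Several of the ideas come from elsewhere. The action of Hecke correspondences on supersingular discs is studied in \cite{GK}. The interplay between \(U_p\) and a large radius of overconvergence was exploited by Buzzard and Calegari \cite{BC}. Lemma~\ref{lem:nondeg} is modelled on the faithfulness theorem of Ardakov and Wadsley \cite{AW} and its use by Fu \cite{Fu}. The inductions in Sections~\ref{sec:prop} and~\ref{sec:five} follow the pattern of the multiscale analysis of Fr\"ohlich and Spencer \cite{FS}.

\subsection{Congruence conventions}

Fix an embedding \(\overline\Q\hookrightarrow\overline\Q_p\). Let \(v\) be the valuation with \(v(p)=1\), and put \(|\cdot|=p^{-v}\). As in \cite{R26}, we call \(x\) and \(y\) \emph{literally} congruent modulo \(p^m\) if \(v(x-y)\geq m\), and \emph{valuatively} congruent if \(v(x-y)>m-1\). The symbol \(\equiv\) denotes literal congruence, which is the stronger notion.

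Let \(B^{(p)}(N,p,m)\) be the least \(B\) with the following property: for every normalized cuspidal eigenform \(f\) on \(\Gamma_1(N)\) there is another one, \(g\), of weight at most \(B\), such that \(a_n(f)\) and \(a_n(g)\) are valuatively congruent modulo \(p^m\) for all \((n,p)=1\). We write \(\log^*m\) for the number of times the logarithm must be applied to \(m\) to reach a number at most \(1\).

\subsection{Main results}

\begin{theorem}[Finiteness modulo \(p^m\)]\label{thm:finite}
Let \(p\) be any prime, \(p\nmid N\) and \(m\geq1\). The \(q\)-expansions of the normalized cuspidal eigenforms on \(\Gamma_1(N)\), of all weights, fall into finitely many literal congruence classes modulo \(p^m\). In particular, Conjecture~\ref{conj} holds.
\end{theorem}

\begin{theorem}[Strong prime-to-\(p\) weight bound]\label{thm:upper}
Let \(p\) be any prime and \(p\nmid N\). There is a constant \(C=C(N,p)\) such that
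\[
B^{(p)}(N,p,m)\leq p^{\,mC^{\log^*m}}\qquad(m\geq2).
\]
The same bound holds for literal congruences.
\end{theorem}

An eigensystem modulo \(p^m\) determines the weight modulo the exponent of \((\Z/p^m\Z)^\times\). Thus the exponent in Theorem~\ref{thm:upper} cannot be less than \(m-O(1)\). Rustom's question is whether this trivial lower bound is the truth in level one, that is, whether \(B^{(p)}(1,p,m)\leq C_p\varphi(p^m)\) for every \(p\).

\begin{theorem}[Lower bound at \(p=5\)]\label{thm:lower}
For every \(m\geq1\),
\[
B^{(5)}(1,5,m)\geq\frac{5^{2m-11}}{m^2}.
\]
\end{theorem}

The proofs use no machine computation. They do not give a value for \(C\), and so do not by themselves extend the tables of \cite{R26}.

\section{Modular forms and Hecke operators on annuli}

\subsection{Hecke operators as band matrices}

Fix an algebraically closed, spherically complete extension \(K\) of \(\overline\Q_p\) with \(v(K^\times)=\Q\), and let \(\cO\) be its valuation ring. Choose a multiple \(N'\geq3\) of \(N\) prime to \(p\). Let \(X\) be the compact modular curve of full level \(N'\) over \(W=W(\overline\F_p)\subset\cO\), and let \(h\) be the number of its supersingular points.

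Identify the formal group at each supersingular point with a fixed formal group of height two. Its automorphism group is \(G=\cO_D^\times\), where \(D\) is the quaternion division algebra over \(\Q_p\). By the theorems of Serre--Tate and Lubin--Tate, the completed local ring at each of these points becomes \(W[[t]]\), with \(t\) lifting a local equation for the Hasse invariant. Let \(\omega_0\) generate the Hodge bundle \(\omega\) over this ring. The group \(G\) acts continuously on \(W[[t]]\omega_0^k\). The stabilizer of \(t\) is the centre \(\Z_p^\times\), which acts by \(z\mapsto z^k\). Pull-back along an isogeny of degree prime to \(p\) is given by an element of \(G\).

Let \(\cH\) be the algebra of \(K\)-linear combinations of prime-to-\(p\) Hecke correspondences on \(X\). An element of \(\cH\) acts on supersingular expansions by an \(h\times h\) matrix over \(K[G]\), independent of the weight. Let \(\cH^0\) be the subring where this matrix has entries in \(\cO[G]\). Averaging over level structures defines a projector \(e\in\cH\) onto forms on \(\Gamma_1(N)\). For \((n,p)=1\), the operators \(T_ne\) lie in \(\cH^0\) after multiplication by a fixed power of \(p\).

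For \(0<s<1\), let \(L_s\) be the ring of Laurent series over \(K\) converging on the circle \(v(t)=s\), with norm \(|\sum c_at^a|_s=\max|c_a|p^{-sa}\). Put \(\cV_k(s)=(L_s\omega_0^k)^h\), with the maximum norm. Modular forms of weight \(k\) embed \(\cH\)-equivariantly in \(\cV_k(s)\). This space has an orthogonal basis indexed by the pairs \(\alpha=(a,b)\), where \(a\in\Z\) is the exponent of \(t\) and \(b\) is a supersingular point.

By an \emph{operator} we mean a family \(A=(A_k)_{k\in\Z}\) of matrices in these bases. We write \(\|A\|_s\) for the supremum over \emph{all} \(k\) of the norm of \(A_k\) on \(\cV_k(s)\). Its logarithm is a convex function of \(s\).

\begin{lemma}[Analyticity along the diagonal]\label{lem:analytic}
Let \(P=(p^2-1)p^4\), \(\Phi\in\cH^0\) and \(\frac13\leq s\leq\frac23\). Then \(\|\Phi\|_s\leq1\), and the following hold.
\begin{enumerate}
\item Translating \(a\) and \(k\) by multiples of \(Pp^j\) changes \(\Phi\) by an operator of norm at most \(p^{-j}\).
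\item The entry of \(\Phi_k\) from \((a+P\theta,b)\) to \((a+P\theta+d,b')\) is a power series in \(\theta\), bounded by \(p^{sd}\) on \(|\theta|\leq p\).
\end{enumerate}
\end{lemma}

\begin{proof}
An element \(g\in G\) multiplies \(t^a\omega_0^k\) by \((gt/t)^a(g\omega_0/\omega_0)^k\). Both ratios are units of the local ring \(W[[t,p/t]]\). Their residues are values of characters of \(G\), and so lie in \(\F_{p^2}^\times\). Elements of the maximal ideal have norm at most \(p^{-1/3}\). Hence the \(P\)-th powers of both ratios are within \(p^{-3}\) of \(1\). The assertions follow on writing these powers as exponentials.
\end{proof}

\subsection{Overconvergent forms}

In this subsection and in the proof of Proposition~\ref{prop:radius} we enlarge \(K\) so that \(v(K^\times)=\mathbf R\). This does not affect operator norms. Implied constants are independent of \(k\).

Let \(X(s)\) be the complement of the discs \(v(t)>s\), and put \(M_k(s)=H^0(X(s),\omega^k)\). The divisor \(Z=\{t=0\}\) has degree \((p-1)\deg\omega\) on each component of \(X\). We can therefore choose \(C_0\) so that, with \(a_k=\lfloor k/(p-1)\rfloor-C_0\),
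\[
H^1\bigl(X,\omega^k(-\mathrm{cusps}-a_kZ)\bigr)=0\qquad(k\in\Z).
\]
Let \(\bt_i\) denote the basis vector of index \((a_k-i,b)\); we suppress \(b\). For each \(i\geq1\) there is then a section \(F_i\) of \(\omega^k(-\mathrm{cusps}-(a_k-i)Z)\) over \(W\) with
\begin{equation}\label{eq:Fi}
F_i-\bt_i\in\bigl(t^{a_k}W[[t]]\omega_0^k\bigr)^h.
\end{equation}
It is a classical cusp form if \(i\leq a_k\). Put \(|F|'_s=p^{sa_k}|F|_s\), so that \(|\bt_i|'_s=p^{si}\) and \(|F_i-\bt_i|'_s\leq1\). The next lemma is a form of the Katz expansion \cite{Katz}.

\begin{lemma}\label{lem:katz}
Every \(F\in M_k(s)\) can be written as \(F_0+\sum_{i\geq1}c_iF_i\) with \(F_0\in H^0(X,\omega^k(-a_kZ))\otimes K\). If \(|F_0|\) is the norm defined by the integral structure, then
\[
|F|'_s\asymp\max\bigl(|F_0|,\ \max_i|c_i|p^{si}\bigr).
\]
In particular, \(|F|'_{s_1}=O(|F|'_s)\) for \(0<s_1\leq s\).
\end{lemma}

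\begin{proof}
Let \(c_i\) be the coefficient of \(\bt_i\) in \(F\). Then \(F-\sum c_iF_i\) extends over the discs to a global section \(F_0\) of \(\omega^k(-a_kZ)\), and \(|F|'_s=\max(|F_0|'_s,|c_i|p^{si})\). This line bundle has bounded degree, so a nonzero section of it on a component of the special fibre vanishes to bounded order. Hence \(|F_0|'_s\asymp|F_0|\).
\end{proof}

\begin{lemma}\label{lem:UV}
Let \(\frac13<s<\frac23\).
\begin{enumerate}
\item There are \(\cH\)-equivariant maps \(V:M_k(s)\to M_k(s/p)\) and \(U:M_k(s/p)\to M_k(s)\), compatible with restriction, such that \(UV=1\). Their norms with respect to \(|\cdot|'\) are \(O(1)\).
\item For \(\Phi\in\cH\), we have \(\|\Phi\|_s=\|\Phi\|_{1-s}\).
\end{enumerate}
\end{lemma}

\begin{proof}
We use the theory of the canonical subgroup, which is valid for all \(p\); see \cite[\S3.10]{Katz} and \cite[\S3]{Bu2}. If \(r=v(t(E))<p/(p+1)\), then \(E\) has a canonical subgroup \(H\), compatible with prime-to-\(p\) isogenies. The dual isogeny \(E/H\to E\) acts on differentials by an element of valuation \(r\). If \(r<1/(p+1)\), then \(v(t(E/H))=pr\). If \(r>1/(p+1)\), then \(v(t(E/H))=1-r\) and the canonical subgroup of \(E/H\) is \(E[p]/H\).

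The map \(E\mapsto E/H\) from \(X(s/p)\) to \(X(s)\) is finite flat of degree \(p\). Let \(V\) be the pull-back and \(pU\) the trace, with \(\omega^k\) transported by the dual isogeny. Then
\[
|VF|_{s/p}=p^{ks/p}|F|_s,\qquad |UF|_s\leq p^{1-ks/p}|F|_{s/p}.
\]
Since \(k-(p-1)a_k\) is bounded, (1) follows. The map \(E\mapsto E/H\) also identifies the circles \(v(t)=s\) with the circles \(v(t)=1-s\). The induced isomorphism \(\cV_k(1-s)\simeq\cV_k(s)\) is \(\cH\)-equivariant and multiplies norms by a constant. This proves (2).
\end{proof}

\section{Compactness of Hecke spectra}

\subsection{The spectral radius}

\begin{proposition}[Independence of the circle]\label{prop:radius}
For \(\Phi\in\cH\), the limit \(\rho(s)=\lim_n\frac1n\log_p\|\Phi^n\|_s\) is independent of \(s\in(\frac13,\frac23)\).
\end{proposition}

\begin{proof}
We may assume that \(\Phi\in\cH^0\). The function \(\rho\leq0\) is convex, so it is either finite or identically \(-\infty\). It is symmetric about \(\frac12\) by Lemma~\ref{lem:UV}. Suppose that it is not constant. Then it has a derivative \(w>0\) at some point \(s\).

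\smallskip
\emph{Step 1: an estimate for small \(i\).} Choose \(\frac13<s'<s<s''<\frac23\) with \(\rho(s')<\rho(s)\), and an integer \(C_1\geq p/(s''-s)\). For \(i\geq1\), we have \(|VF_i|'_{s''/p}=O(p^i)\). Cutting the expansion of Lemma~\ref{lem:katz} after the index \(C_1i\) gives \(VF_i=F'+F''\), where \(F'\in M_k(s')\) and
\[
|F'|'_{s'}=O(p^{(1+C_1)i}),\qquad |F''|'_{s/p}=O(1).
\]
Now \(\Phi^n\bt_i=U\Phi^nF'+\Phi^nUF''+\Phi^n(\bt_i-F_i)\). By Lemmas~\ref{lem:katz} and~\ref{lem:UV}, the first term has norm \(O(p^{(1+C_1)i}\|\Phi^n\|_{s'})\), and the others have norm \(O(\|\Phi^n\|_s)\). Hence there is \(\varepsilon>0\) such that
\begin{equation}\label{eq:boundary}
|\Phi^n\bt_i|'_s\leq p^{n\rho(s)+o(n)}\qquad(1\leq i\leq\varepsilon n).
\end{equation}

\smallskip
\emph{Step 2: normalized entries.} For \(i,d\in\Z\), let \(\psi_{n,d}(i)\) be the \(h\times h\) block of \(\Phi_k^n\) from \(\bt_i\) to \(\bt_{i+d}\), multiplied by \(\pi_1^d\pi_2^n\), where \(|\pi_1|=p^s\) and \(|\pi_2|=p^{-\rho(s)}\). The following hold uniformly in \(k\), \(i\) and \(d\).
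\begin{enumerate}
\item[(a)] \(|\psi_{n,d}(i)|\leq p^{o(n)}\).
\item[(b)] For each \(\varepsilon'>0\) there is \(c>0\) such that \(|\psi_{n,d}(i)|\leq p^{-cn}\) if \(n\) is large and \(d/n\notin[w-\varepsilon',w+\varepsilon']\).
\item[(c)] \(|\psi_{n,d}(i)|\leq p^{-si+o(n)}\) if \(1\leq i\leq\varepsilon n\).
\end{enumerate}
Here (b) follows from \(|\psi_{n,d}(i)|\leq p^{\mp\delta d-n\rho(s)}\|\Phi^n\|_{s\pm\delta}\) for small \(\delta\), and (c) is \eqref{eq:boundary}.

Write \(i=i_0+P\theta\). By Lemma~\ref{lem:analytic}, each \(\psi_{n',d}\) with \(n'\leq n\) is within \(p^{-n}\), on \(|\theta|\leq1\), of a polynomial in \(\theta\) of degree at most \(\Delta=(1-\rho(s))n\). For a polynomial \(\psi\) of degree at most \(\Delta\), Newton's interpolation formula gives
\begin{equation}\label{eq:bernstein}
|\psi(\theta+y)-\psi(\theta)|\leq\Delta|y|\sup_{\Z_p}|\psi|\qquad(\theta\in\Z_p,\ |y|\leq1/\Delta),
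\end{equation}
because \(|\binom yj|\leq\Delta|y|\) for \(1\leq j\leq\Delta\).

\smallskip
\emph{Step 3: vanishing to high order.} Fix integers \(L\geq3\) and \(J\) with
\[
\varepsilon(L-1)\geq2w,\qquad Jw>7P(1-\rho(s)).
\]
Let \(n=2L^Jn_0\), with \(n_0\) large. For an integer \(i\in[-wn/3,-wn/6]\), cut \([0,n]\) at the points
\[
\tau_j=\lfloor-i/w\rfloor+L^jn_0\qquad(0\leq j\leq J).
\]
The \(J+2\) pieces have length at least \(n_0\). The corresponding factorization of \(\Phi^n\) expresses \(\psi_{n,d}(i)\) as a sum of products of \(J+2\) blocks \(\psi_{n',d'}(i')\). This is also an identity of power series in \(\theta\).

Take \(\varepsilon'=w/(8L^J)\), and consider one of these products. Either (b) applies to one of its factors, or else the index reached at time \(\tau_j\) lies in \([wn_0/2,\,2wL^jn_0]\) for each \(j\). In the second case (c) applies to each of the \(J\) middle factors, since \(\tau_{j+1}-\tau_j=(L-1)L^jn_0\).

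Let \(r=p^{-\delta n}\), where \(\delta>0\) is fixed and so small that \(r^J\) exceeds \(p^{-cn_0}\), \(p^{-swn_0/2}\) and \(p^{-n}\). By \eqref{eq:bernstein}, in both cases the product is at most \(r^Jp^{o(n)}\) on the whole \(\theta\)-disc of radius \(r\) around \(i\). So in each residue class of \(i\) modulo \(P\), after translating \(\theta\), the polynomial \(\psi\) approximating an entry of \(\psi_{n,d}\) satisfies
\[
|\psi(\theta)|\leq r^Jp^{o(n)}\qquad(|\theta-j|\leq r,\ 0\leq j<M),
\]
where \(M\geq wn/(7P)\). Note that \(\deg\psi<JM\).

\smallskip
\emph{Step 4: interpolation.} The rational function \(\psi/\binom\theta M^J\) is the sum of its principal parts at \(0,\ldots,M-1\). On \(|\theta-j|=r\) we have \(|\binom\theta M|\geq r\), so the principal part at \(j\) is at most \(p^{o(n)}\) there. It is therefore at most \(r^{1/2}p^{o(n)}\) where \(|\theta-j|\geq r^{1/2}\). As \(\binom\theta M\) is integral on \(\Z_p\), we get \(|\psi|\leq r^{1/2}p^{o(n)}\) at the points of \(\Z_p\) at distance at least \(r^{1/2}\) from every \(j\). At the other points the same bound follows from \eqref{eq:bernstein}.

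All of this is uniform in \(k\) and \(d\). Hence \(\|\Phi^n\|_s<p^{n\rho(s)}\) for large \(n_0\), which contradicts the submultiplicativity of the norm.
\end{proof}

\subsection{Resolvents and spectral projectors}

Fix \(s_0\notin\Q(\sqrt2)\) and \(\gamma_0>0\) with \(s_0\pm\gamma_0\in(\frac13,\frac23)\). From now on, norms without a subscript are taken at \(s_0\). The \emph{size} of an entry \(c\) in row \(\alpha=(a,b)\) and column \(\beta=(a',b')\) is \(|c|p^{-s_0(a-a')}\). The size of a minor is weighted in the same way. Let \(d(\alpha,\beta)\) be the usual distance between \(a\) and \(a'\). For \(0\leq\gamma\leq\gamma_0\), put
\[
[A]_\gamma:=\max_\pm\|A\|_{s_0\pm\gamma}=\sup_{k,\alpha,\beta}\ p^{\gamma d(\alpha,\beta)}\operatorname{size}(A_{k,\alpha\beta}).
\]

For \(\Phi\in\cH^0\), let \(\Sigma(\Phi)\) be the set of multiplicative seminorms \(\zeta\) on \(K[x]\), extending \(|\cdot|\), such that \(\zeta(\phi)\leq\|\phi(\Phi)\|\) for all \(\phi\). This is a compact subset of the Berkovich unit disc. It contains every eigenvalue of \(\Phi\) on every \(\cV_k(s_0)\). By our choice of \(K\), every point of the Berkovich disc is either a point of \(\cO\) or the supremum norm on a disc \(v(x-x_0)\geq\mu\); see \cite[\S1.4]{Ber}. With \(x_0\) fixed, we denote this norm by \(|\cdot|_\mu\) and call \(\mu\) its \emph{depth}.

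Call \(\mu>0\) \emph{admissible} if \(\mu\in\Q(\sqrt2)\setminus\Q\). The Laurent series in \(y=x-x_0\) converging on \(v(y)=\mu\) then form a field \(K_\mu\), with absolute value \(|\cdot|_\mu\).

Suppose that \(\mu\) is admissible and \(|\cdot|_\mu\notin\Sigma(\Phi)\). Then \(\|\phi(\Phi)\|<|\phi|_\mu\) for some polynomial \(\phi\). By Proposition~\ref{prop:radius}, after replacing \(\phi\) by a power, we even have \([\phi(\Phi)]_{\gamma_0}<|\phi|_\mu\). Thus \(\phi(x)-\phi(\Phi)\) is invertible over \(K_\mu\) by a geometric series. So is its factor \(\Phi-x\), and the resolvent
\[
\cG:=(\Phi-x)^{-1}=\sum_{l\in\Z}\cG_ly^l
\]
satisfies \([\cG]_{\gamma_0}<\infty\). Each \(\cG_l\) is a limit of polynomials in \(\Phi\).

Put \(\Pi=-\cG_{-1}\). Comparing coefficients in \((\Phi-x)\cG=1\) gives \((\Phi-x_0)^l\Pi=-\cG_{-1-l}\) and \(1-\Pi=(\Phi-x_0)^{l+1}\cG_l\) for \(l\geq0\). Consequently, if \(\|\cG\|\leq p^R\), then
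\begin{equation}\label{eq:proj}
\|(\Phi-x_0)^l\Pi\|\leq p^{R-l\mu}\qquad(l\geq0).
\end{equation}
Moreover, \(\Pi\) fixes every eigenvector with eigenvalue \(x_0\). Any \(\zeta\in\Sigma(\Phi)\) extends to the closure of \(K[\Phi]\), and \(\zeta(1-\Pi)=0\) if \(\zeta(y)<p^{-\mu}\).

\subsection{Continuation of the resolvent}

The next lemma gives an approximate denominator for a row of the resolvent. It allows us to pass from one depth to a greater one.

\begin{lemma}[Approximate denominators]\label{lem:minor}
Let \(\Phi\in\cH^0\), \(x_0\in\cO\), and let \(\mu\) be admissible. Suppose that \([\cG]_\gamma\leq p^R\), with \(R\geq0\). Fix \(k\), an index \(\alpha\), and \(n\geq1\). Let \(I=\{\beta:d(\alpha,\beta)\leq2n\}\). Among the maximal minors of the columns \(I\) of \(\Phi_k-x\), let \(D_\alpha\in K[x]\) be one of largest size over \(K_\mu\). Then there are rows \(\bc\) and \(\br\) of power series in \(y\) such that
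\[
\bc\,(\Phi_k-x)=D_\alpha\mathbf 1_\alpha+\br,
\]
where \(\mathbf 1_\alpha\) is row \(\alpha\) of the identity matrix. Regarded as rows of index \(\alpha\), they satisfy
\[
\operatorname{size}(\bc_\beta)\leq p^{R-\gamma d(\alpha,\beta)}|D_\alpha|_\mu,\qquad
\operatorname{size}(\br_\beta)\leq p^{2R-\gamma\max(n,d(\alpha,\beta))}|D_\alpha|_\mu.
\]
\end{lemma}

\begin{proof}
Let \(S\) be the square submatrix with determinant \(D_\alpha\). By maximality and Cramer's rule, \(|Su|=|(\Phi_k-x)u|\geq p^{-R}|u|\) for \(u\) supported on \(I\). Row \(\alpha\) of \(D_\alpha S^{-1}\) is therefore a row \(\bc_0\) of polynomials of size at most \(p^R|D_\alpha|_\mu\). We have \(\bc_0(\Phi_k-x)=D_\alpha\mathbf 1_\alpha+\br_0\), where \(\br_0\) obeys the same bound and vanishes on \(I\). Hence
\[
D_\alpha\mathbf 1_\alpha\cG=\bc_0-\br_0\cG.
\]
Split the left side as \(\bc+\bc_-\), where \(\bc_-\) collects the negative powers of \(y\). The bound on \(\bc\) is immediate. The bound stated for \(\br\) holds for \(\bc_-\): use the right side when \(d(\alpha,\beta)\leq n\), and the left side otherwise. Since \([\Phi-x]_\gamma\leq1\), it also holds for \(\br=-\bc_-(\Phi_k-x)\). This row equals \(\bc(\Phi_k-x)-D_\alpha\mathbf 1_\alpha\), so it consists of power series.
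\end{proof}

\begin{theorem}[Compactness]\label{thm:compact}
For \(\Phi\in\cH^0\), the set \(\Sigma(\Phi)\) is a compact subset of \(\cO\).
\end{theorem}

\begin{proof}
We must show that \(\Sigma(\Phi)\) contains no norm of finite depth. Suppose that it contains one with centre \(x_0\), and let \(\mu_*\) be the least depth that occurs with this centre. Replacing \(\Phi\) by \(p\Phi\), we may assume that \(\mu_*\geq1\). Choose an admissible \(\mu\) with
\[
\mu_*-\frac{\gamma_0}{10h}<\mu<\mu_*.
\]
The resolvent at depth \(\mu\) satisfies \([\cG]_{\gamma_0}\leq p^R\) for some \(R\geq0\). It is essential that \(\gamma_0\) does not depend on \(\mu\).

Apply Lemma~\ref{lem:minor} with \(\gamma_0n\geq4R+2\). Since \(\deg D_\alpha\leq5hn\), we have \(|D_\alpha|_{\mu_*}\geq p^{-\gamma_0n/2}|D_\alpha|_\mu\). Thus \(\br\) has size at most \(p^{-1}|D_\alpha|_{\mu_*}\) at depth \(\mu\), and so at every greater depth. By Lemma~\ref{lem:analytic}(1), this remains true if we use \(D_\alpha\) and the translate of \(\bc\) for all indices and weights congruent to \((\alpha,k)\) modulo \(Pp^j\), where \(j\geq\gamma_0n\). So finitely many polynomials \(D_\alpha\) suffice.

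Let \(\phi\) be their product, and multiply row \(\alpha\) by \(\phi/D_\alpha\). We obtain power series \(A(y)\) and \(E(y)\), with operator coefficients, such that
\[
A(y)(\Phi-x)=\phi(x)-E(y),
\]
and \(E\) has norm at most \(p^{-1}|\phi|_{\mu'}\) at each depth \(\mu'\in[\mu,\mu_*]\). Choose an admissible \(\mu'\in(\mu,\mu_*)\) with \(p^{-1}|\phi|_{\mu'}<|\phi|_{\mu_*}\), and let \(\Pi\) be the projector at depth \(\mu'\).

For every \(j\geq1\), the series \(\phi^j-E^j\) is a left multiple of \(\Phi-x\). It is therefore killed by the substitution \(\sum A_ly^l\mapsto\sum A_l(\Phi-x_0)^l\Pi\). By \eqref{eq:proj},
\[
\|\phi(\Phi)^j\Pi\|=O\bigl(p^{-j}|\phi|_{\mu'}^j\bigr).
\]
On the other hand, \(|\cdot|_{\mu_*}\in\Sigma(\Phi)\) takes the value \(1\) at \(\Pi\). So the left side is at least \(|\phi|_{\mu_*}^j\). This is a contradiction for large \(j\).
\end{proof}

\section{Propagation of resolvent bounds}\label{sec:prop}

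By Theorem~\ref{thm:compact}, resolvents exist at all admissible depths. We now bound them. Fix a prime \(\ell\nmid pN'\), and let \(T\in\cH^0\) be the operator \(T_\ell\) at level \(N'\).

\subsection{A differential equation for eigenvectors}

Put \(\partial=t\,d/dt\). Let \(\cD\) be the Banach ring of operators \(\sum_jc_j(p\partial)^j\) with \(c_j\in L_{s_0}\) tending to zero, normed by \(\max|c_j|\).

Let \(G^1_j\) be the group of elements of reduced norm one in \(1+p^j\cO_D\). Fix \(j_0\geq2\) so large that \(gt/t\) and \(g\omega_0/\omega_0\) are within \(p^{-3}\) of \(1\) for all \(g\in G^1:=G^1_{j_0}\). Put \(Z_0=1+p^{j_0}\Z_p\), so that \(G'=Z_0\times G^1\) is open and normal in \(G\). The Iwasawa algebra \(\Lambda=\Z_p[[G^1]]\) is a Noetherian domain. In weight \(\lambda\), an element \(g\in G^1\) acts by
\[
\pi_\lambda(g)=(g\omega_0/\omega_0)^\lambda\sum_{j\geq0}\frac{\log(gt/t)^j}{j!}\,\partial^j\in\cD.
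\]
This defines ring homomorphisms \(\pi_\lambda:\Lambda\otimes K\to\cD\), depending continuously on \(\lambda\in\Z_p\).

For \(u\in\cV_k(s_0)\), let \(\tilde u=(gu)_g\), where \(g\) runs over representatives of \(G'\backslash G\). Then \(|\tilde u|=|u|\). For \(\Phi\in\cH^0\), we have \(\widetilde{\Phi u}=\tilde\Phi\tilde u\), with a square matrix \(\tilde\Phi\) over \(\cO[G']\). Let \(\tilde\Phi_\lambda\) be the matrix over \(\cO[G^1]\) obtained by sending \(z\in Z_0\) to \(z^\lambda\).

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
For all \(\lambda\in\Z_p\) and \(x_1\in K\), there are a matrix \(Q\) over \(\Lambda\otimes K\) and an element \(q\in\Lambda\otimes K\) such that
\[
Q(\tilde T_\lambda-x_1)=q\cdot\mathrm{Id},\qquad\pi_\lambda(q)\neq0.
\]
\end{lemma}

\begin{proof}
First, \(\pi_\lambda\) is injective. Indeed, regard \(q\) as a measure on \(G^1\). If \(\pi_\lambda(q)=0\), then
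\[
\int(gt)^a(g\omega_0/\omega_0)^\lambda\,dq(g)=0\qquad(a\geq0).
\]
The map \(g\mapsto gt\) is a continuous injection of \(G^1\) into the field \(L_{s_0}\). By Kaplansky's theorem \cite{Kap}, polynomials in this map are dense among continuous functions \(G^1\to L_{s_0}\). Hence \(q=0\). It remains to find \(Q\) with \(q\neq0\).

By the compatibility of isogenies with the Weil pairing, there are \(n_\beta\in\Z_p^\times\) such that the group elements in the entry \((\beta,\beta')\) of \(\tilde T\) have reduced norm \(\ell n_\beta/n_{\beta'}\). Choose a character \(\chi:\Z_p^\times\to K^\times\) with \(\chi(z^2)=z^\lambda\) on \(Z_0\). Then \(\tilde T_\lambda\) is conjugate to \(\chi(\ell)\tilde T_0\) by \(\operatorname{diag}(\chi(n_\beta))\). So we may assume that \(\lambda=0\).

If \(x_1\) is transcendental over \(\Q_p\), then \(\tilde T_0-x_1\) is not a zero divisor among matrices over the Noetherian domain \(\Lambda[x_1]\). We invert it over the skew field of fractions and clear denominators.

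Otherwise, let \(\phi\in\Z_p[x]\) be nonzero with root \(x_1\). It suffices to show that \(\phi(\tilde T_0)\) is invertible over the skew field of fractions of \(\Lambda\), that is, that its cokernel has rank zero. By a theorem of Harris \cite[Theorem~2.1]{BLLS}, the \(G^1_j\)-coinvariants of a finitely generated \(\Lambda\)-module of rank \(r\) have \(\Z_p\)-rank \((r+o(1))[G^1:G^1_j]\). Modulo \(G^1_j\), the matrix \(\ell\tilde T_0\) is the adjacency operator \(A_1\) for \(\ell\)-isogenies on a finite set \(Y_j\). This set consists of the supersingular points together with a trivialization of the formal group modulo \(Z_0G^1_j\). We must show that a fixed number has multiplicity \(o(\#Y_j)\) as an eigenvalue of \(A_1\).

We work over \(\mathbf C\). Let \(A_n\) be the sum over cyclic isogenies of degree \(\ell^n\). Let \(\langle\ell\rangle\) be the permutation induced by multiplication by \(\ell\); its order is bounded independently of \(j\). A supersingular curve has finitely many endomorphisms of a given degree, and the non-scalar ones lie outside \(Z_0G^1_j\) for large \(j\). Hence, for fixed \(n\geq1\) and large \(j\), all the operators \(\langle\ell\rangle^aA_n\) have trace zero. So \(A_n\) has trace zero on each eigenspace \(\langle\ell\rangle=\zeta\). On that eigenspace \(\zeta^{-1/2}A_1\) is self-adjoint, and its moments therefore converge to those of the spectral measure of the \((\ell+1)\)-regular tree; see \cite[\S\S2 and~8]{Se}. This measure has no atoms, which proves the claim.
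\end{proof}

Now let \(\mu\) be admissible, and extend scalars from \(K\) to \(K_\mu\). Since \(s_0\notin\Q(\sqrt2)\), the ring \(L_{s_0}\) is still a field, which we denote by \(L\). A nonzero vector \(u\) over \(L\) has a \emph{leading exponent}, namely the unique \(a\in\Z\) with \(-\log_p|u|\in as_0+\Q(\sqrt2)\). It is the exponent of \(t\) in the largest terms of \(u\).

\begin{proposition}[Sparseness of leading exponents]\label{prop:sparse}
There are constants \(c_0,c,\varrho>0\) with the following property. Let \(\Phi\in T+p^{c_0}\cH^0\), let \(x\in K_\mu\) be within \(p^{-c_0}\) of \(\Sigma(T)\), and let \(k\in\Z\) and \(H\geq c_0\). Then the leading exponents of the nonzero vectors \(u\) with
\[
|(\Phi_k-x)u|\leq p^{-H}|u|
\]
lie in at most \(\varrho\) residue classes modulo \(p^{\lfloor cH\rfloor}\).
\end{proposition}

\begin{proof}
Since \(\Z_p\times\Sigma(T)\) is compact, we may assume that \((k,x)\) is close to a fixed point \((\lambda,x_1)\) of this set. Take \(Q\) and \(q\) from Lemma~\ref{lem:nondeg}. For \((k,x,\Phi)\) close enough to \((\lambda,x_1,T)\), the matrix \(\pi_k(Q(\tilde\Phi_k-x))\) differs from \(\pi_\lambda(q)\) by a matrix of smaller norm. Divide it on the left by the last coefficient of \(\pi_\lambda(q)\) of maximal norm, and call the result \(\Theta\).

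Up to an error of norm less than one, \(\Theta\) is a monic scalar polynomial in \(p\partial\), of some degree \(d\), with coefficients of norm at most one. Multiplying by \(p\partial\) if necessary, we may take \(d\geq1\). Repeated division by this polynomial gives
\[
(p\partial)^d=Q'\Theta+\sum_{j<d}A_j(p\partial)^j,
\]
where \(Q'\) and the matrices \(A_j\) over \(L\) have norm at most one. Thus the vector \(\bu=((p\partial)^j\tilde u)_{j<d}\), which lies in \(L^\varrho\) for a fixed \(\varrho\), satisfies
\[
|\bu|=|u|,\qquad|\nabla\bu|\leq\epsilon|\bu|,\qquad\epsilon=O(p^{-H}).
\]
Here \(\nabla=p\partial-A\), and the matrix \(A\) has norm at most one and is independent of \(u\).

Suppose that \(u_0,\ldots,u_\varrho\) are vectors as in the statement whose leading exponents are distinct modulo \(p^l\). Put \(\delta_j=|\bu_0\wedge\cdots\wedge\bu_j|/\prod_{i\leq j}|\bu_i|\), so that \(\delta_0=1\) and \(\delta_\varrho=0\). We claim that
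\begin{equation}\label{eq:wedge}
\max(\epsilon,\delta_j)\geq p^{-l}\delta_{j-1}^2.
\end{equation}
Suppose not. Write \(\bu_j=\sum_{i<j}f_i\bu_i+\br\), with \(f_i\in L\) and \(|\br|=(\delta_j/\delta_{j-1})|\bu_j|<|\bu_j|\). Any linear combination of \(\bu_0,\ldots,\bu_{j-1}\) has norm at least \(\delta_{j-1}\) times that of its largest term. Hence \(|f_i\bu_i|\leq|\bu_j|/\delta_{j-1}\). Applying \(\nabla\) and using the same fact again, we get
\[
|(p\partial f_i)\bu_i|\leq\max(\epsilon,\delta_j)\,\delta_{j-1}^{-2}\,|\bu_j|<p^{-l}|\bu_j|.
\]
So whenever \(|f_i\bu_i|\geq|\bu_j|\), the leading exponent of \(f_i\) is divisible by \(p^l\). These terms \(f_i\bu_i\), together with \(\bu_j\), then have distinct leading exponents and hence distinct norms. This gives \(|\br|\geq|\bu_j|\), a contradiction.

If \(\epsilon<p^{-2^\varrho l}\), then \eqref{eq:wedge} gives \(\delta_j\geq p^{-(2^j-1)l}\) by induction, which is false for \(j=\varrho\). So we may take \(c=2^{-\varrho-1}\) and \(c_0\) large.
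\end{proof}

\subsection{Propagation in depth}

\begin{theorem}[Resolvent bound]\label{thm:resolvent}
There are constants \(c_1\) and \(C\) with the following property. Let \(\Phi\in T+p^{c_1}\cH^0\), let \(x_0\) be within \(p^{-c_1}\) of \(\Sigma(T)\), and let \(\mu\geq c_1\) be admissible. Then the resolvent of \(\Phi\) at depth \(\mu\) satisfies
\[
\log_p\|\cG\|\leq\mu\,C^{\log^*\mu}.
\]
\end{theorem}

\begin{proof}
We will take \(c_1\geq c_0\). Suppose that \([\cG]_\gamma\leq p^R\) at a depth \(\mu\geq2c_0\), with \(R\geq\mu\). We first bound the number \(\nu\) of zeros of the polynomial \(D_\alpha\) of Lemma~\ref{lem:minor} in the disc of depth \(\mu\).

Gaussian elimination with largest pivots gives an orthogonal basis \((u_j)\) of the vectors supported on \(I\) whose images under \(\Phi_k-x\) are orthogonal. Put \(\sigma_j=|(\Phi_k-x)u_j|/|u_j|\geq p^{-R}\). The largest size of an \(l\times l\) minor of these columns is the product of the \(l\) largest \(\sigma_j\). Expanding \(D_\alpha(x+z)\) in powers of \(z\), we find
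\[
p^{\nu\mu/2}\leq\frac{|D_\alpha|_{\mu/2}}{|D_\alpha|_\mu}\leq\prod_j\max\bigl(1,p^{-\mu/2}/\sigma_j\bigr).
\]
At most \(h\) of the \(u_j\) share a leading exponent. By Proposition~\ref{prop:sparse}, the number of \(j\) with \(\sigma_j\leq p^{-H}\) is \(O(1+np^{-cH})\) for \(H\geq\mu/2\). Integrating over \(\mu/2\leq H\leq R\) gives \(\nu\mu=O(R+np^{-c\mu/2})\). We choose \(n=\lceil Rp^{c\mu/2}\rceil\), so that
\[
\nu=O(R/\mu).
\]

Let \(\mu^+\) be admissible, with \(\mu<\mu^+\leq p^{c\mu/4}\). Put \(R^+=C_2R\mu^+/\mu\), where the constant \(C_2\) is chosen so that \(R+\nu\mu^+\leq R^+\) for all \(\alpha\) and \(k\). Put also
\[
\eta=3R^+/n=O(p^{-c\mu/4}),
\]
and suppose that \(\eta\leq\gamma\). In passing to depth \(\mu^+\), the sizes of \(\bc\) and \(\br\) do not increase, while \(|D_\alpha|_{\mu^+}\geq p^{-\nu\mu^+}|D_\alpha|_\mu\). The rows \(\bc/D_\alpha\) and \(\br/D_\alpha\) therefore form operators \(A\) and \(E\) over \(K_{\mu^+}\) with
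\[
A(\Phi-x)=1+E,\qquad[A]_\gamma\leq p^{R^+},\qquad[E]_{\gamma-\eta}\leq p^{2R^+-\eta n}<1.
\]
The resolvent at depth \(\mu^+\) exists by Theorem~\ref{thm:compact}, and so equals \((1+E)^{-1}A\). Thus our hypothesis holds at depth \(\mu^+\), with \((R,\gamma)\) replaced by \((R^+,\gamma-\eta)\).

We iterate this from a large admissible depth \(\mu_0\), taking \(\mu^+\geq p^{c\mu/5}\) at every step but the last. If \(\mu_0\) is large enough, the losses \(\eta\) sum to less than \(\gamma_0\). To start the induction, cover \(\Sigma(T)\) by finitely many discs of depth \(\mu_0\). The corresponding resolvents of \(T\) satisfy \([\cG]_{\gamma_0}\leq p^{R_0}\) for some \(R_0\geq\mu_0\). If \(c_1>R_0\), then so do those of \(\Phi\). A given depth \(\mu\) is reached in \(\log^*\mu+O(1)\) steps, and each step multiplies \(R/\mu\) by \(C_2\).
\end{proof}

\subsection{Comparison with modular forms}

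\begin{theorem}[Weight reduction]\label{thm:reduction}
There is a constant \(C=C(N,p)\) with the following property. Let \(u\in\cV_k(s_0)\) be nonzero, with \(eu=u\) and \(T_nu=a_n(u)u\) for all \((n,p)=1\). For every \(m\geq2\), there is a normalized cuspidal eigenform \(g\) on \(\Gamma_1(N)\), of weight at most \(p^{mC^{\log^*m}}\), such that
\[
a_n(g)\equiv a_n(u)\pmod{p^m}\qquad((n,p)=1).
\]
\end{theorem}

\begin{proof}
Choose \(c_2\geq c_1\) with \(p^{c_2}T_ne\in p^{c_1}\cH^0\) for all \((n,p)=1\). Consider a finite sum
\[
\Phi=T+p^{c_2}\sum_nz_nT_ne,\qquad z_n\in\cO,
\]
and let \(x_0\) be its eigenvalue on \(u\). Choose an admissible \(\mu\) between \(m+c_2\) and \(m+c_2+1\). Theorem~\ref{thm:resolvent} gives \(\|\cG\|\leq p^R\), with \(R=\mu C^{\log^*\mu}\) independent of the \(z_n\). Let \(\Pi\) be the associated projector.

Since \(e\Pi u=u\), some column \((a,b)\) of \(e\Pi\) in weight \(k\) contains an entry of size at least \(p^{-1}\). By Lemma~\ref{lem:analytic}(1) and the resolvent identity, translating \(a\) and \(k\) by multiples of \(Pp^j\) changes \(e\Pi\) by \(O(p^{2R-j})\). So we may fix \(j=2R+O(1)\) such that the same is true of the column \((a',b)\) in weight \(k'\), whenever \((a',k')\equiv(a,k)\) modulo \(Pp^j\).

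Choose \(0\leq a'<Pp^j\), and then choose \(k'=O(p^j)\) so that \(i=a_{k'}-a'\geq3j\). The section \(F_i\) of \eqref{eq:Fi} is a cusp form of weight \(k'\), and \(|F_i-\bt_i|\leq p^{-j}|\bt_i|\). Hence \(e\Pi F_i\neq0\).

Since \(\Pi\) is a limit of polynomials in \(\Phi\), it commutes with \(e\) and acts on \(S_{k'}(\Gamma_1(N))\) through the Hecke algebra. Its image there is nonzero, and so contains a normalized eigenform \(g\). By \eqref{eq:proj}, the eigenvalue of \(\Phi\) on \(g\) is congruent to \(x_0\) modulo \(p^{m+c_2}\). The weight of \(g\) is at most a number \(B=O(p^{2R})\) independent of the \(z_n\).

There are finitely many normalized eigenforms of weight at most \(B\). Suppose that none satisfies the congruences in the statement. Since the residue field of \(K\) is infinite, we can then choose the \(z_n\) so that none has \(\Phi\)-eigenvalue congruent to \(x_0\) modulo \(p^{m+c_2}\). This is a contradiction. Enlarging \(C\) gives the stated bound.
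\end{proof}

\part{Computations in level one}

\section{The prime \texorpdfstring{\(5\)}{5}: a lower bound modulo \texorpdfstring{\(5^m\)}{5\^{}m}}\label{sec:five}

In this section \(p=5\) and \(N=1\). The valuation of a power series on a polydisc is its Gauss valuation, and congruences between power series are understood accordingly. We study eigenforms that are close to the Eisenstein series of weight \(4\).

\subsection{Hecke operator identities}

Put
\[
A=\frac{\eta(5\tau)^5}{\eta(\tau)},\qquad A'=\frac{\eta(\tau)^5}{\eta(5\tau)}.
\]
For \(\kappa\geq1\), the space \(M_{4\kappa}(\Gamma_0(5))\) has the basis
\[
v_\theta=125^{\theta/2}A^bA'^{\,b'},\qquad b=\kappa+\theta,\quad b'=\kappa-\theta,\quad-\kappa\leq\theta\leq\kappa.
\]

\begin{lemma}\label{lem:T2}
There are power series \(H_d(\theta,\kappa)\in5^{d/2}\Q_5\langle\theta,\kappa\rangle\), with \(H_{-d}(\theta,\kappa)=H_d(-\theta,\kappa)\), such that
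\[
T_2v_\theta=(-1)^{\kappa+\theta}\sum_{d\in\Z}H_d(\theta,\kappa)v_{\theta+d}.
\]
They satisfy \(v(H_{\pm d})\geq1+d/2\) for \(d\geq1\), and
\[
H_0\equiv\tfrac32+\tfrac52(3\kappa^2-2\kappa-3\theta^2)\pmod{25},\qquad
H_2\equiv25\,b'(b'^{\,5}-b')\pmod{125}.
\]
\end{lemma}

\begin{proof}
The function \(z=A'(2\tau)/A'(\tau)-1=5q+15q^2+\cdots\) is a coordinate on \(X_0(10)\), with cusps \(0,-\frac54,-1,\infty\). Put \(w=5/(4z)\). Comparing divisors and leading coefficients gives the classical identities (compare \cite{Ma})
\[
\frac{A(2\tau)}{A(\tau)}=\frac1{4(1+w)},\qquad
f:=\frac A{A'}=\frac{16}{125}\,\frac{z^3(1+w)^2}{1+z}.
\]
The ratio \(T_2v_\theta/v_\theta\) is the trace from \(X_0(10)\) to \(X_0(5)\) of
\[
\psi=2^{4\kappa-1}\frac{v_\theta(2\tau)}{v_\theta(\tau)}=\frac{4^{b'}}2(1+w)^{-b}(1+z)^{b'}.
\]
Its coefficient at \(f^d\) is the sum of the residues of \(\psi f^{-d}\,df/f\) at \(z=0\) and \(z=-\frac54\). This sum is the residue along the \(5\)-adic annulus \(0<v(z)<1\). Since \(df/f=(\frac2{1+w}+\frac1{1+z})\,dz/z\), we obtain for \(d\geq0\)
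\begin{multline*}
H_d=\frac{(-4)^{b'}}2\Bigl(\frac{5^{3/2}}{16}\Bigr)^d\sum_{j\geq0}\Bigl(\frac54\Bigr)^j
\biggl[2\binom{-b-2d-1}j\binom{b'+d}{j+3d}\\
+\binom{-b-2d}j\binom{b'+d-1}{j+3d}\biggr].
\end{multline*}
The Fricke involution commutes with \(T_2\) and sends \(f\) to \(1/(125f)\). It therefore sends \(v_\theta\) to a fixed multiple of \(v_{-\theta}\), which gives the symmetry and the terms with \(d<0\).

The \(j\)-th summand has valuation at least \(j-v(j!)-v((j+3d)!)\). For \(d\geq1\), this is at least \(-\lfloor(3d-1)/4\rfloor\geq1-d\), which gives the bound on \(v(H_d)\). Only \(j=0,1\) contribute to \(H_0\) modulo \(25\). With \((-4)^{b'}\equiv1-5b'\), they give \(\frac32+\frac52(3bb'-b-b')\). Only \(j=0\) contributes to \(H_2\) modulo \(125\), and the bracket is then
\[
\frac{b'}{240}\,(b'+1)b'(b'-1)(b'-2)(b'-3).\qedhere
\]
\end{proof}

For example, the formula gives the eigenvalue \(-4\) on the cusp form \(AA'\) of weight \(4\). It also gives \(H_0(\pm1,1)=9\), the eigenvalue on the two Eisenstein series of that weight.

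\subsection{An equation for \texorpdfstring{\(a_2\)}{a2}}

\begin{proposition}\label{prop:blocks}
For each \(j\geq1\), there is a power series \(F\in\Z_5\langle\vartheta,\sigma,\xi\rangle\), even in \(\vartheta\), with the following properties.
\begin{enumerate}
\item We have \(F\equiv F_2+5^jF_3\pmod{5^{2j}}\), where \(F_2\) and \(F_3\) are forms of degrees \(2\) and \(3\) over \(\Z_5\), and
\[
F_2\equiv\vartheta^2+\sigma^2+\xi^2,\qquad F_3\equiv\sigma^3\pmod5.
\]
\item Let \(\sigma\geq0\) be an integer, and put
\begin{equation}\label{eq:coords}
\kappa=1+5^j\sigma,\qquad x=H_0(1,\kappa)+5^{j+2}\xi.
\end{equation}
There is a square matrix \(\mathbf K(\xi)\) over \(\Z_5\langle\xi\rangle\) which is singular at \(\xi\in\cO\) exactly when \(x\) is an eigenvalue of \(T_2\) on \(M_{4\kappa}(\Gamma_0(5))\). Its diagonal \(2\times2\) blocks are indexed by the integers \(\vartheta\equiv\sigma\pmod2\) with \(-\sigma\leq5\vartheta\leq\sigma\), and have determinants \(F(\vartheta,\sigma,\xi)\). Its other entries have valuation at least \(2\cdot5^j\).
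\end{enumerate}
\end{proposition}

\begin{proof}
Until the last paragraph we use the unscaled variables \(\kappa=1+\sigma\) and \(x=H_0(1,\kappa)+25\xi\). We eliminate indices from the matrix \((T_2-x)/25\), indexed by all \(\theta\in\Z\), by taking successive Schur complements.

Call \(\theta\) even or odd according to the parity of \(\kappa+\theta\). By Lemma~\ref{lem:T2}, the diagonal entry has valuation \(-2\) at an odd index, and \(-1\) at an even index with \(\theta\not\equiv\pm1\pmod5\). The remaining indices form pairs \(\{5\vartheta-1,5\vartheta+1\}\), with \(\vartheta\equiv\sigma\pmod2\). An entry at distance \(d\geq1\) from the diagonal has valuation at least \(d/2-1\).

The Schur complement on these pairs is thus a convergent sum over paths whose intermediate indices are eliminated ones. A path of total length \(l>0\) contributes a term of valuation at least \(l/2-1\), and each odd intermediate index adds \(1\). So the block from the pair \(\vartheta\) to the pair \(\vartheta+2n\) is a matrix \(K_n^{(0)}\) over \(\Z_5\langle\vartheta,\sigma,\xi\rangle\), and \(v(K^{(0)}_{\pm n})\geq5n-2\geq3n\) for \(n\geq1\). Only the direct entries contribute to \(K_0^{(0)}\) modulo \(5\). By Lemma~\ref{lem:T2},
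\begin{equation}\label{eq:block}
K_0^{(0)}\equiv\begin{pmatrix}-\xi+3\vartheta&(\sigma+2)(\sigma^5-\sigma)\\(\sigma+2)(\sigma^5-\sigma)&-\xi-3\vartheta\end{pmatrix}\pmod5.
\end{equation}

For an integer \(\kappa\geq1\), the span of the \(v_\theta\) with \(-\kappa\leq\theta\leq\kappa\) is stable under \(T_2\). Paths that leave this range therefore contribute zero. Hence this Schur complement, and each of the later ones, restricts to the corresponding Schur complement of the finite matrix. For \(\kappa=1\), the range contains only the pair \(\vartheta=0\), and \(T_2-9\) has a two-dimensional kernel. So the diagonal block vanishes at \((\vartheta,\sigma,\xi)=(0,0,0)\) at every stage.

Let \(\mathcal P_j\) be the polydisc on which \(\vartheta,\sigma,\xi\) have valuation at least \(j\). Put \(w_0=3\) and \(w_{j+1}=5w_j-1\), so that \(w_j>2\cdot5^j\). At stage \(j\) we retain the pairs with \(5^j\mid\vartheta\), and write \(K_n^{(j)}\) for the block from \(\vartheta\) to \(\vartheta+2\cdot5^jn\). We claim that these blocks are power series on \(\mathcal P_j\) such that:
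\begin{enumerate}
\item[(a)] \(v(K^{(j)}_{\pm n})\geq j+w_jn\) for \(n\geq1\);
\item[(b)] the linear and quadratic terms of \(K_0^{(j)}\) are integral and congruent modulo \(5\) to those of \eqref{eq:block}, and the higher terms have valuation at least \(3j\) on \(\mathcal P_j\).
\end{enumerate}
This holds for \(j=0\). Assume it for \(j\), and restrict to \(\mathcal P_{j+1}\). If \(5\nmid n\), the diagonal block at \(\vartheta+2\cdot5^jn\) is congruent to \(5^j\operatorname{diag}(6n,-6n)\) modulo \(5^{j+1}\). This follows from \eqref{eq:block} for \(j=0\) and from (b) for \(j\geq1\). We may therefore eliminate these blocks, and a path of total length \(l\) contributes a term of valuation at least \(j+w_jl\). This gives (a) for \(j+1\). It also shows that the diagonal block changes on \(\mathcal P_{j+1}\) by a series of valuation at least \(j+2w_j>3(j+1)\), which gives (b).

Finally, replace the three variables by \(5^j\) times themselves, and divide the matrix at stage \(j\) by \(5^j\). Let \(F\) be the determinant of its diagonal block. It is even in \(\vartheta\) by the symmetry in Lemma~\ref{lem:T2}. Assertion (2) follows from (a). Assertion (1) follows from (b), since the determinant of \eqref{eq:block} is congruent to \(\xi^2+\vartheta^2+\sigma^2+\sigma^3\) modulo \((5,\sigma^4)\).
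\end{proof}

\subsection{Final estimate}

The surface \(F=0\) folds over the \((\vartheta,\sigma)\)-plane along a curve defined over \(\Q_5\). Near that curve, a congruence between eigenvalues forces a congruence twice as deep between integers bounded in terms of the weights.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The assertion is trivial for \(m\leq6\), so assume that \(m\geq7\). Let \(j\) be least with \(5^j\geq m\), and put \(M=m-j-3\geq2\). Take \(F\) from Proposition~\ref{prop:blocks}, and note that \(2\cdot5^j>2M\).

\smallskip
\emph{Step 1: a point of the fold with a small integral slope.} In the ring \(\Z_5\langle\sigma^{\pm1}\rangle[[\xi]]\), Hensel's lemma gives two roots \(\vartheta=\pm\phi(\sigma,\xi)\) of \(F\), with \(\phi\equiv2\sigma\) modulo \((5,\xi)\). By Proposition~\ref{prop:blocks}(1), \(\phi\equiv\phi_1+5^j\phi_2\pmod{5^{2j}}\). Here \(\phi_1\) and \(\phi_2\) are homogeneous of degrees \(1\) and \(2\), and
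\[
\phi_1\equiv2\sigma(1+\xi^2/\sigma^2)^{1/2}\pmod5,\qquad\phi_2\equiv\sigma^2\pmod{(5,\xi)}.
\]
The equation \(\partial\phi/\partial\xi=0\) has a solution \(\xi_*(\sigma)\in5\Z_5\langle\sigma^{\pm1}\rangle\). By homogeneity, the critical value satisfies
\[
\phi(\sigma,\xi_*(\sigma))\equiv\alpha\sigma+5^j\beta\sigma^2\pmod{5^{2j}},\qquad\alpha\in\Z_5,\quad\beta\in1+5\Z_5.
\]
Choose an integer \(0\leq n<5^{j+1}\) congruent to \(\alpha+2\cdot5^j\) modulo \(5^{j+1}\). By Hensel's lemma, the derivative of the critical value equals \(n\) at some \(\sigma_*\in1+5\Z_5\). Put \(\xi_0=\xi_*(\sigma_*)\). Then
\[
\phi(\sigma_*+y,\xi_0+z)\equiv\phi(\sigma_*,\xi_0)+ny+cz^2\pmod{(y^2,yz,z^3)}
\]
in \(\Z_5[[y,z]]\), with \(c\) a unit. Put \(\xi_1=\xi_0+5^{M-1}\). For \(i\in\{0,1\}\) and \((\sigma,\xi)\equiv(\sigma_*,\xi_i)\pmod{5^M}\), it follows that
\begin{equation}\label{eq:fold}
\phi(\sigma,\xi)-n\sigma\equiv\phi(\sigma_*,\xi_0)-n\sigma_*+i\,c\,5^{2M-2}\pmod{5^{2M-1}}.
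\end{equation}

\smallskip
\emph{Step 2: both classes occur.} Fix \(i\in\{0,1\}\). Choose integers \(\sigma\equiv\sigma_*\) and \(\vartheta\equiv\phi(\sigma_*,\xi_i)\) modulo \(5^{2M}\), of equal parity, with \(0\leq5\vartheta\leq\sigma\). Then \(v(F(\vartheta,\sigma,\xi_i))\geq2M\). As a series in \(\xi\), the determinant of each diagonal block of \(\mathbf K\) is a unit times a monic quadratic polynomial. So the determinant of the block \(\vartheta\) has a zero in the disc \(v(\xi-\xi_i)\geq M\), and all these determinants have Gauss valuation at most \(2M\) on that disc.

Since \(2\cdot5^j>2M\), the series \(\det\mathbf K\) differs from their product by a series of smaller Gauss norm. It therefore also has a zero in the disc. This zero gives a simultaneous eigenvector of the \(T_n\), \(5\nmid n\), in \(M_{4\kappa}(\Gamma_0(5))\). Through the canonical subgroup, it restricts to a nonzero element of \(\cV_{4\kappa}(s_0)\) fixed by \(e\). By Theorem~\ref{thm:reduction}, its eigensystem modulo \(5^m\) is that of a cuspidal eigenform of level one. Hence it is valuatively congruent modulo \(5^m\) to the eigensystem of a level-one eigenform \(g_i\) of weight \(k_i\leq B:=B^{(5)}(1,5,m)\).

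\smallskip
\emph{Step 3: the weights are large.} The identity \(a_2^2-a_4=2^{k-1}\) shows that \(k_i\equiv4\kappa\pmod{4\cdot5^{m-1}}\). The two eigenvalues of \(T_2\) are congruent modulo \(5^{m-1}\). So the coordinates \((\sigma_i,\xi_i')\) of \(g_i\) defined by \eqref{eq:coords} are congruent to \((\sigma_*,\xi_i)\) modulo \(5^M\).

The matrix \(\mathbf K\) is singular at these coordinates. Hence one of its diagonal blocks has determinant of valuation at least \(2\cdot5^j\). After a change of sign, this gives an integer \(\vartheta_i\) with
\[
-\sigma_i\leq\vartheta_i\leq\sigma_i,\qquad\vartheta_i\equiv\phi(\sigma_i,\xi_i')\pmod{5^{2M}}.
\]
By \eqref{eq:fold}, the integers \(\vartheta_0-n\sigma_0\) and \(\vartheta_1-n\sigma_1\) differ by a nonzero multiple of \(5^{2M-2}\). Their ordinary absolute values are at most \(5^{j+1}\sigma_i\leq5B/4\). Since \(5^j<5m\), we conclude that
\[
B\geq5^{2M-3}=5^{2m-2j-9}\geq\frac{5^{2m-11}}{m^2}.\qedhere
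\]
\end{proof}

\part{Applications}

\section{Finiteness and strong prime-to-\texorpdfstring{\(p\)}{p} weight bounds}

We return to arbitrary \(p\) and \(N\).

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let \(f\) be a normalized cuspidal eigenform of weight \(k\) on \(\Gamma_1(N)\). Apply Theorem~\ref{thm:reduction} to its image in \(\cV_k(s_0)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Theorem~\ref{thm:upper}, there are finitely many possibilities for \((a_n(f))_{(n,p)=1}\) modulo \(p^m\). For \(a_p(f)\) we argue as in \cite[\S3.1]{KRW}. The number of eigenvalues of \(T_p\) on \(S_k(\Gamma_1(N))\) of valuation less than \(m\) is bounded independently of \(k\) \cite{Bu1}. These eigenvalues are permuted by \(\operatorname{Gal}(\overline\Q_p/\Q_p)\). They therefore have bounded degree, and so lie in one finite extension of \(\Q_p\). Thus \(a_p(f)\) takes finitely many values modulo \(p^m\). The same is true of \(\chi_f(p)p^{k-1}\), where \(\chi_f\) is the character of \(f\). By the Hecke recursion, these data determine \(f\) modulo \(p^m\).
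\end{proof}

It is observed in \cite{R26} that \(B^{(5)}(1,5,3)=598\) agrees with the expression \((p+1)\varphi(p^m)-2\), as do several values at \(p=3\). By Theorem~\ref{thm:lower}, this expression is too small for \(p=5\) and every \(m\geq16\).

A gap remains between our two bounds. The factor \(C^{\log^*m}\) arises because each step in the proof of Theorem~\ref{thm:resolvent} loses a constant, and we have not been able to remove it.

\paragraph{Question.} For fixed \(N\) and \(p\), is \(B^{(p)}(N,p,m)\) bounded by a fixed power of \(p^m\)?

\end{document}
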